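# One source and one time trace determine a spacetime

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $\Box_gu+F(x,u)=f$ on a globally hyperbolic spacetime of any dimension $d\ge3$. We show that there is a single source $f$, independent of the spacetime and of $F$, such that the trace of the solution on one timelike curve determines the causal diamond of that curve up to conformal diffeomorphism. The same trace determines all $u$-derivatives of $F$ along the solution, up to the conformal gauge. A Baire generic source of class $C^m$ works, for every integer $m>d/2$. No $C^\infty$ source works.

## 1. Introduction

### Previous results

Kurylev, Lassas and Uhlmann [KLU] considered $\Box_gu+au^2=f$ in dimension four, with $a$ nowhere zero. They proved that the source-to-solution map near a timelike curve determines the conformal class of the causal diamond of the curve. The strongest relevant extensions known to me are these.

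- Lassas, Uhlmann and Wang [LUW] treated general nonlinearities in dimension four.
- Feizmohammadi, Lassas and Oksanen [FLO] treated $u^k$, $k\ge3$, in all dimensions $d\ge3$, with the metric known in the source and receiver regions.
- Nursultanov, Oksanen and Tzou [NOT] showed, for $u^3$ and $d=4$, that it suffices to observe the solutions on one timelike curve.
- Chen, Lu and Zhang [CLZ] recovered analytic nonlinearities, including their linear part, on a known four-dimensional spacetime without null cut points.

All these theorems use infinitely many experiments. Results with one source are known for linear equations. Helin, Lassas and Oksanen [HLO] treat certain time-independent metrics, and Feizmohammadi and Kian [FK] treat time-dependent potentials in Minkowski space. A remark in the arXiv source file of [KLU] suggests that one source should give an *approximate* reconstruction within a compact class of spacetimes without conjugate points.

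We prove exact uniqueness from one experiment, assuming nothing about the geometry beyond global hyperbolicity.

### Statement

Fix integers $d\ge3$ and $m>d/2$. Put
$$Z=[-1,1]\times\{|x'|\le1\}\subset\mathbb R^d,\qquad V=\operatorname{int}Z,\qquad\mu(s)=(s,0),\quad |s|\le1 .$$
Let $X_m$ be the Banach space of real $C^m$ functions on $\mathbb R^d$ supported in $Z$.

A *model* consists of:

- a smooth globally hyperbolic spacetime $(M,g)$ of dimension $d$;
- a smooth embedding of a neighbourhood of $Z$ in $M$ that makes $\mu$ future timelike;
- a real function $F\in C^\infty(M\times\mathbb R)$ with $F(x,0)=0$.

We regard $Z$ as a subset of $M$. It may be an arbitrarily thin tube, and $g|_Z$ is unknown. Set
$$D=I^+(\mu(-1))\cap I^-(\mu(1)).$$
Let $M_0$ be the causal past of a smooth spacelike Cauchy surface lying strictly to the future of $Z$. A *solution* is a continuous real function on $M_0$, supported in $J^+(Z)$, that satisfies
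$$\Box_gu+F(x,u)=f$$
in the sense of distributions. It is unique, and it exists when $f$ is small in $X_m$.

Our only nonlinearity assumption is:

**(N)** For each $x$ in a dense subset of $D$, there is $k\ge2$ with $\partial_z^kF(x,u(x))\ne0$.

It holds if $F(x,\cdot)$ is real analytic and nonlinear for a dense set of $x$. It also holds for small $f$ if at every $x\in\overline D$ some $\partial_z^kF(x,0)$, $k\geq2$, is nonzero.

**Theorem 1.** *There is a dense $G_\delta$ set $\mathcal U\subset X_m$, depending only on $d$ and $m$, with the following property. Let $f$ be a nonzero multiple of an element of $\mathcal U$. Let $u,u'$ be solutions with source $f$ in two models $(M,g,F)$ and $(M',g',F')$, both satisfying (N). Suppose that*
$$u(\mu(s))=u'(\mu(s)),\qquad-1<s<1.$$

*(a) There are a time-orientation preserving diffeomorphism $\Psi:D\to D'$ and $\omega\in C^\infty(D)$ with $\Psi^*g'=e^{2\omega}g$. Near $\mu((-1,1))$ we have $\Psi=\mathrm{id}$ and $\omega=0$.*

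*(b) Put $\alpha=(d-2)/2$, and define the conformal transforms*
$$\tilde u=e^{\alpha\omega}\,u'\circ\Psi,\qquad \tilde F(x,z)=e^{(\alpha+2)\omega}F'(\Psi(x),e^{-\alpha\omega}z)-z\,e^{-\alpha\omega}\Box_ge^{\alpha\omega}.$$
*Then $\partial_z^kF(x,u(x))=\partial_z^k\tilde F(x,\tilde u(x))$ for all $x\in D$ and all $k\ge1$.*

For example, let $F=az^k$ and $F'=a'z^k$, where $k\ge2$ and $a,a'$ are nonzero on dense sets. Then (b) gives $a=e^{(\alpha+2-k\alpha)\omega}a'\circ\Psi$. If $a=a'=1$ and $k\ne(d+2)/(d-2)$, then $\Psi$ is an isometry.

Finite regularity of the source is necessary.

**Theorem 2.** *For every $f\in C^\infty\cap X_m$ there are two models, with nonlinearities $az^2$ and $a'z^2$ and $a,a'$ nowhere zero, whose solutions agree on all of $Z$ but whose diamonds are not conformal.*

Theorem 1 thus replaces the source-to-solution maps of [KLU] and [NOT] by one function of one real variable. It also covers all $d\ge3$ and all nonlinearities satisfying (N). We do not claim stability, and we do not treat the quasilinear or disjoint-region settings of [FLO].

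### Method and credit

The source is a lacunary sum of oscillating probes. At the frequency of one probe, the earlier probes form a slowly varying background and the later ones are negligible. The metric is unknown and only countably many probes are available, so they cannot be aimed exactly. We therefore use real phases, whose interaction is stable under perturbation. The interaction detects when two null rays meet, and this suffices to construct $\Psi$.

Packing countably many probes into one source goes back to [HLO, FK]. The use of wave interactions comes from [KLU]. Three-wave interactions with nearly parallel rays come from [CLOP, FLO]. Recovery of a potential from the subprincipal term follows [FO].

Replacing $F(x,z)$ by $c^{-1}F(x,cz)$ and $u$ by $u/c$ reduces Theorem 1 for the source $cf$ to that for $f$. We therefore assume $f\in\mathcal U$.

## 2. The source

Put $N=4m+10$. Fix a smooth function that is positive on the open unit ball and zero outside it. A *rational bump* is a rational translate and dilate of this function with support in $V$. A *rational phase* is a polynomial of degree at most two with rational coefficients. A *probe* is a family
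$$P_h=\sum_{j=1}^n2\chi_j\cos(\phi_j/h),\qquad n\in\{1,3\},$$
formed from rational bumps $\chi_j$ and rational phases $\phi_j$. There are countably many probes.

Let $\mathcal U$ consist of those $f\in X_m$ such that, for every probe $P$ and every $k\ge2$, there are $0<h<1/k$ and $f_h\in C_c^\infty(V)$ with
$$\|f_h\|_{C^k}\le|\log h|,\qquad\|f-f_h-h^NP_h\|_{C^m}<h^k.\tag{1}$$
For fixed $P$ and $k$ this condition is open. It is dense because $C_c^\infty(V)$ is dense in $X_m$ and $\|h^NP_h\|_{C^m}=O(h^{N-m})$. So $\mathcal U$ is a dense $G_\delta$.

A concrete element is $\sum_kh_k^NP^{(k)}_{h_k}$, where the list $P^{(k)}$ contains every probe infinitely often and $h_k$ decreases sufficiently fast.

Once a probe is chosen, $h\to0$ always runs through a sequence given by (1) with $k\to\infty$. We write $\varepsilon=h^N$. Let $\mathcal S$ be the class of *slow* families: smooth functions depending on $h$, each derivative of which is locally $O(|\log h|^C)$ for some $C$.

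### Expansion of the solution

Let $H^k$ be the Sobolev space of functions on $M_0$ supported in the compact set $J^+(Z)\cap M_0$. We use the standard energy estimates. The retarded inverse $Q$ of $\Box_g$ maps $H^k$ to $H^{k+1}$. For bounded $W$, the retarded inverse $Q_W$ of $\Box_g+W$ maps $H^0$ to $H^1$, with norm controlled by $\sup|W|$.

Apply Moser's inequality $\|F(x,u)\|_{H^k}\le C_k(\|u\|_\infty)\|u\|_{H^k}$ repeatedly to $u=Q(f-F(x,u))$. For $f\in H^k$ this gives
$$\|u\|_{H^{k+1}}\le C_k(\|u\|_\infty)\,(1+\|f\|_{H^k}).\tag{2}$$

Since $m>d/2$, the map $w\mapsto w+QF(x,w)$ is smooth on $H^m$. Its derivative at $u$ is $I+QW$ with $W=\partial_zF(x,u)$, and this has the inverse $I-Q_WW$. Here $Q_W$ is bounded on $H^m$ by bootstrapping, since $W$ multiplies $H^k$ for $k\le m$. Thus solutions exist, and depend smoothly on the source in $H^m$, near $f$. The same holds near $0$.

Let $u_h$ be the solution with source $f_h$. Then $u-u_h=O(h^{N-m})$ uniformly, and $u_h\in\mathcal S$ by (2). Put
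$$F_k=\partial_z^kF(x,u_h)\in\mathcal S,\qquad G=Q_{F_1}.$$
As $F_1$ is locally uniformly bounded, the norms of $G:H^k\to H^{k+1}$ grow at most like powers of $|\log h|$. The same is true with any compact subset of $M_0$ in place of $Z$.

Interpolating between $C^0$ and $C^{2k}$ gives:
$$\text{a slow family that is locally }O(h^{N-m})\text{ on an open set lies in }h^4\mathcal S\text{ there.}\tag{3}$$

Put $\chi_{-j}=\chi_j$ and $\phi_{-j}=-\phi_j$. Taylor's formula for the solution map at $f_h$ gives, in the supremum norm,
$$u=u_h+\varepsilon\sum v_j+\varepsilon^2\sum v_{jk}+\varepsilon^3\sum v_{jkl}+O(\varepsilon^3h^{10}).\tag{4}$$
The indices run over $\pm1,\dots,\pm n$, and
$$v_j=G(\chi_je^{i\phi_j/h}),\quad v_{jk}=-\tfrac12G(F_2v_jv_k),\quad v_{jkl}=-G\big(F_2v_jv_{kl}+\tfrac16F_3v_jv_kv_l\big).\tag{5}$$
Indeed, the remainder is $O(h^{4(N-m)})$. If we stop after the linear term, the remainder is $O(h^{2(N-m)})$.

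## 3. High-frequency waves

### Causal facts

Let $\Phi_t$ be the Hamilton flow of $\frac12g(\xi,\xi)$. For a nonzero null covector $p=(x,\xi)$, let $L(p)$ be the half of its orbit running from $p$ to the future, including $p$. For non-null $p$, put $L(p)=\{p\}$. The *ray* $\Gamma(p)$ is the projection of $L(p)$ to $M$. It depends only on the direction $\mathbb Rp$.

We use the following standard consequences of global hyperbolicity; see [BEE].

**(C1)** If $p_k\to p\ne0$, $z_k\in\Gamma(p_k)$ and $z_k\to z$, then $z\in\Gamma(p)$. For null rays the affine parameters also converge. This follows because inextendible causal curves leave every compact set.

**(C2)** The set $D$ is connected and causally convex. The arrival time $\tau(q)=\min\{s:q\le\mu(s)\}$ is a continuous function $D\to(-1,1)$, nondecreasing along rays. It is strictly increasing along rays that miss $\mu$, because a null path with a corner joins chronologically related points.

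**(C3)** Call a null segment from $x$ to $q>x$ *direct* if it stays achronal when prolonged slightly past $x$. This is an open condition, by lower semicontinuity of the null cut function. By the corner argument, any other null geodesic through $q$ meets a direct segment only at $q$.

Every $q\in D$ is the endpoint of a direct segment starting in any given neighbourhood of $\mu((-1,1))$. If $q\in\mu$, take a short segment. Otherwise, take the null geodesic to $q$ from the last point of $\mu$ in $J^-(q)$, and shorten it slightly.

**(C4)** The points conjugate to a given point along a null geodesic are isolated.

### Regular phases

A *leg* is a null orbit segment from $(x,\xi)$ to $(y,\eta)=\Phi_T(x,\xi)$ with $x<y$. The parameter $T$ can have either sign.

Let $\phi$ be real with $d\phi(x)=\xi$. Suppose that $z\mapsto\pi\Phi_T(z,d\phi(z))$ is a local diffeomorphism at $x$, where $\pi$ is the projection to $M$. The method of characteristics then gives a phase $S(t,z)$ near $(T,y)$ with
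$$\partial_tS+\tfrac12g(d_zS,d_zS)=0,$$
whose graph $d_zS$ is the image of the graph of $d\phi$ under $\Phi_t$. Write $B=\nabla_z^2S(T,y)$. Differentiating the equation gives
$$\partial_tS=0,\qquad d_z\partial_tS=-B\eta^\sharp,\qquad\partial_t^2S=B(\eta^\sharp,\eta^\sharp)\qquad\text{at }(T,y).$$

We call $\phi$ *regular* for the leg if, in addition, $B(\eta^\sharp,\eta^\sharp)\ne0$. In that case $\partial_tS=0$ has a smooth solution $t=T(z)$ near $y$. The *transported phase* is $\psi(z)=S(T(z),z)$. Each $(z,d\psi(z))$ is the endpoint of a leg $\gamma_z$ starting at a point $(X(z),d\phi(X(z)))$, with $X(y)=x$. By the implicit function theorem, all these objects persist and vary smoothly when $\phi$ is perturbed.

**Lemma 3.** *The Hessians $\nabla^2\phi(x)$ of regular phases form an open dense set. The resulting Hessians $\nabla^2\psi(y)$ fill a nonempty open subset of the space of symmetric forms annihilating $\eta^\sharp$.*

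*Proof.* Hessians correspond to Lagrangian planes transverse to the fibre, and these form an open dense subset of the Lagrangian Grassmannian. Hence $d\Phi_T$ induces a diffeomorphism $\nabla^2\phi(x)\mapsto B$ between open dense sets of symmetric forms. This proves the first claim. Moreover,
$$\nabla^2\psi(y)=B-\frac{B\eta^\sharp\otimes B\eta^\sharp}{B(\eta^\sharp,\eta^\sharp)}.$$
This form annihilates $\eta^\sharp$. Adding to $B$ a form that annihilates $\eta^\sharp$ adds the same form to $\nabla^2\psi(y)$. ∎

The next lemma is Maslov's construction with a slow potential. Caustics between $x$ and $y$ are allowed.

**Lemma 4.** *Let $\phi$ be regular for a leg in the interior of $M_0$. Let $W\in\mathcal S$ be real and locally uniformly bounded. There are neighbourhoods $U$ of $x$ and $U'$ of $y$, and a smooth nowhere zero function $\kappa$ on $U'$, all independent of $W$, such that for every $b\in\mathcal S$ supported in $U$,*
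$$Q_W(be^{i\phi/h})=h^{3/2}e^{i\psi/h}c\quad\text{on }U',\qquad c\in\kappa\cdot(b\circ X)+h\mathcal S.\tag{6}$$
*If $\tilde c$ corresponds to the same $b$ and another such potential $\tilde W$, then*
$$\tilde c(z)-c(z)\in\frac{ih}2\,c(z)\int_0^{T(z)}(\tilde W-W)(\gamma_z(t))\,dt+h^2\mathcal S.\tag{7}$$

*Proof.* By complex conjugation we may assume $T>0$. Prolong the leg $\gamma$ slightly, to a parameter $T_1>T$. We first solve
$$\partial_tw=\tfrac{ih}2(\Box_g+W)w,\qquad w(0)=be^{i\phi/h},$$
modulo $O(h^\infty)$ for $0\le t\le T_1$.

Divide $[0,T_1]$ into short intervals $[t_{l-1},t_l]$, with $T$ interior to one of them. On each interval, work in a chart and solve the Hamilton–Jacobi equation with $S_l(t_{l-1},z,\theta)=z\cdot\theta$ near the leg. Then solve the transport equation
$$\big(\partial_t+\nabla S_l+\tfrac12\Box_gS_l\big)a_l=\tfrac{ih}2(\Box_g+W)a_l\tag{8}$$
to all orders in $h$. As initial value take a cutoff in $(z,\theta)$ with small support, equal to one near $\Phi_{t_{l-1}}(x,\xi)$. We get $a_l\in a_l^0+h\mathcal S$, where $a_l^0$ is independent of $h$ and $W$ and is nonzero on the leg.

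The operator
$$w_0\longmapsto(2\pi h)^{-d}\iint e^{i(S_l(t,z,\theta)-z'\cdot\theta)/h}a_l\,w_0(z')\,dz'd\theta$$
solves the evolution problem modulo $O(h^\infty)$ for data microlocalised where the cutoff equals one. It moves wave front sets by the flow. For small $U$, composing these operators therefore gives $w$, with $w(t)$ supported close to $\gamma(t)$.

Near $(T,y)$, the composition is a single oscillatory integral. Its critical points are the trajectories that start on the graph of $d\phi$ and lie over $z$ at time $t$. The kernel of its Hessian consists of the linearised trajectories that start tangent to this graph and end tangent to the fibre. By regularity, the critical point is unique and nondegenerate.

Stationary phase cancels the factors $(2\pi h)^{-d}$ and gives $w=e^{iS/h}a$. Modulo $h\mathcal S$, the amplitude $a$ is a fixed nonvanishing function times the value of $b$ at the start of the trajectory.

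Now put $v=-\frac{ih}2\int_0^{T_1}w\,dt$. This function has compact support, and
$$(\Box_g+W)v=be^{i\phi/h}-w(T_1)+O(h^\infty).$$
For small $U'$ and small cutoffs, $w(T_1)$ is supported outside $J^-(U')$. So $Q_W(be^{i\phi/h})=v+O(h^\infty)$ on $U'$. Only $t$ near $T$ contributes there, and stationary phase in $t$ gives (6).

By (8), changing $W$ to $\tilde W$ changes $a_l$ by $\frac{ih}2a_l^0\int_{t_{l-1}}^t(\tilde W-W)$ modulo $h^2\mathcal S$, the integral being taken along the trajectory. Evaluating these changes at the critical point gives (7). ∎

### Differentiation along the solution

Let $q\in D$. By (C3) and Lemma 3, there is a leg from $V$ to $q$ with a regular quadratic phase. Perturb the phase to a rational one; the perturbed leg $\gamma_q$ still ends at $q$. Use a probe with $n=1$, this phase, and a small bump that is positive at $X(q)$. Near $q$,
$$u=u_h+2\varepsilon h^{3/2}\operatorname{Re}(e^{i\psi/h}c_\infty)+o(\varepsilon h^{3/2}),\qquad c_\infty=\kappa\cdot(\chi_1\circ X),\quad c_\infty(q)\ne0.\tag{9}$$

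Let $H(x,z)$ be smooth, and let $\zeta$ be a test function supported near $q$. Since $H(x,u_h)$ is slow and $d\psi\ne0$, Taylor expansion and integration by parts give
$$\lim_{h\to0}\ \varepsilon^{-1}h^{-3/2}\int\zeta e^{-i\psi/h}H(x,u(x))\,dx=\int\zeta c_\infty\,\partial_zH(x,u(x))\,dx.\tag{10}$$

Consequently, if $H(x,u(x))$ vanishes on an open subset of $D$, then so does every $\partial_z^kH(x,u(x))$. By (N), $\partial_z^2F(x,u(x))$ is therefore nonzero on a dense open subset of $D$.

Call $q\in D$ *active* if one of the following holds:

- **(A1)** $\partial_z^3F(q,u(q))\ne0$;
- **(A2)** $\partial_z^3F(x,u(x))=0$ for all $x$ near $q$, and $\partial_z^2F(q,u(q))\ne0$.

We have shown that the active points form an open dense subset of $D$.

## 4. The three-wave signal

### Which terms reach the observer

Let $y=\mu(s_0)$ with $|s_0|<1$. Let $p_j=(x_j,\xi_j)$, $j=1,2,3$, be nonzero covectors over $V$, not necessarily null. Write $\Gamma_j=\Gamma(p_j)$ and $L_{\pm j}=\pm L(p_j)$. We call these data *separated* in the model if
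$$y\notin\Gamma_j,\qquad x_j\notin\Gamma_k\quad(j\ne k).$$
By (C1) this is an open condition. Assume it in this subsection.

If two of the rays meet, then both are null and they are not tangent there. Otherwise one would contain the initial point of the other. In particular, their intersection is closed and discrete. We can therefore choose $y^+\in\mu$ slightly after $y$ so that
$$K:=\Gamma_1\cap\Gamma_2\cap\Gamma_3\cap J^-(y)=\Gamma_1\cap\Gamma_2\cap\Gamma_3\cap J^-(y^+).$$
Put $C=J^+(Z)\cap J^-(y^+)$, a compact set.

Suppose that $\xi_j=d\phi_j(x_j)$ for rational phases $\phi_j$. For each small $r>0$, choose rational bumps with $\chi_j(x_j)>0$, supported within distance $r$ of $x_j$. The terms (5) now depend on $r$ and $h$.

We use the semiclassical wave front set $\mathrm{WF}_h$, including the zero section and fibre infinity [DZ, Appendix E]. Say that $w$ is *carried by* a compact set $\Lambda\subset T^*M|_C$ if, for every neighbourhood of $\Lambda$ in $T^*M$, the part of $\mathrm{WF}_h(w)$ over $C$ lies in that neighbourhood for all small $r$. All sets below are restricted to $C$. All families are supported in $J^+(Z)$, and each of their derivatives is polynomially bounded in $1/h$.

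**Lemma 5.** *(i) If $w_1,w_2$ are carried by $\Lambda_1,\Lambda_2$ and $b\in\mathcal S$, then $bw_1w_2$ is carried by the fibrewise sum $\Lambda_1+\Lambda_2$.*

*(ii) If $w$ is carried by $\Lambda$, then $Gw$ is carried by $\bigcup_{0\ne p\in\Lambda}L(p)$, together with the zero section if $\Lambda$ meets it.*

*Proof.* Part (i) follows by convolving localised Fourier transforms.

For (ii), let $\mathcal P=h^2(\Box_g+F_1)$. We use semiclassical ellipticity and propagation of singularities [DZ, Appendix E]: outside $\mathrm{WF}_h(\mathcal Pv)$, the set $\mathrm{WF}_h(v)$ is characteristic and invariant under the Hamilton flow. The term $h^2F_1$ is $O(h^{3/2})$ in $C^\infty$, and is absorbed in these estimates by the usual iteration.

Since $Gw$ vanishes in the distant past, these facts and the compactness of $C$ prove (ii), except that they leave the zero section undecided.

Suppose that $\Lambda$ misses the zero section. For small $r$, the rest of $\mathrm{WF}_h(Gw)$ over $C$ is then at positive distance from it. Take a compactly supported semiclassical cutoff $A$, microsupported very near the zero section and microlocally equal to the identity near the zero section over $C$. Then
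$$\mathcal PAGw=[\mathcal P,A]Gw+h^2Aw=O(h^\infty)\quad\text{near }J^-(y^+).$$
Causality and the energy estimates give $AGw=O(h^\infty)$ there. ∎

For a real function $\Theta$ with $\Theta'(s_0)\ne0$, and $\zeta$ supported sufficiently near $s_0$, define
$$I_h(w)=\int\zeta(s)e^{-i\Theta(s)/h}w(\mu(s))\,ds.$$
This is $O(h^\infty)$ when $w$ is slow.

Call $w$ *quiet* if it is carried by a set whose fibre over $y$ is contained in $\{0\}$. In that case too, $I_h(w)=O(h^\infty)$, once $r$ and then $\operatorname{supp}\zeta$ are small. Indeed, near $y$ the family $w$ is, modulo $O(h^\infty)$, a superposition of waves $e^{ix\cdot\xi/h}$ with $|\xi\cdot\dot\mu|<|\Theta'(s_0)|/2$, and we can integrate by parts.

Call $v_{jkl}$ *mixed* if $\{|j|,|k|,|l|\}=\{1,2,3\}$.

**Lemma 6.** *All terms in (5) other than the mixed ones are quiet. The source of a mixed term is carried by $L_j+L_k+L_l$, which lies over $K$. In particular, if $K=\emptyset$ then $I_h(u)=O(\varepsilon^3h^{10})$.*

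*Proof.* Apply Lemma 5 repeatedly. The term $v_j$ is carried by $L_j$, the term $v_{jj}$ by $2L_j$, and $v_{j,-j}$ by the zero section.

A combination of two nonparallel null covectors with nonzero coefficients is not null. So for $|j|\ne|k|$, the term $v_{jk}$ is carried by $L_j+L_k$.

The source of a third-order term that is not mixed is carried by $L_j$, by $3L_j$, or by a set $2L_j+L_k$ with $|j|\ne|k|$. The last set is non-null. Applying $G$ enlarges none of these sets, and they all lie over $\Gamma_1\cup\Gamma_2\cup\Gamma_3$, which does not contain $y$.

The claim about mixed terms follows from Lemma 5(i). The last claim then follows from (4). ∎

### Configurations

A *configuration* in $M$ consists of three legs from $p_j=(x_j,\xi_j)$, $x_j\in V$, to $(q,\eta_j)$, and a fourth leg from $(q,\eta_0)$ to a point over $y\in\mu((-1,1))$. We require that $q\in D$, that $\eta_0,\dots,\eta_3$ are pairwise nonparallel, and that
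$$\eta_0=\eta_1+\eta_2+\eta_3.$$

The configuration is *clean* if it is separated in $M$ and $\Gamma_1\cap\Gamma_2\cap J^-(y)=\{q\}$. This is an open condition on configurations. Away from $q$, use (C1) and compactness. Near $q$, use the fact that distinct geodesics in a convex neighbourhood meet at most once.

The configuration is *rational* if there are rational phases $\phi_j$, regular for the three incoming legs, whose transported phases have a sum $\psi=\psi_1+\psi_2+\psi_3$ that is regular for the fourth leg.

**Lemma 7.** *Every configuration is a limit of rational ones.*

*Proof.* Three distinct null directions are linearly independent. Extend $\eta_1^\sharp,\eta_2^\sharp,\eta_3^\sharp$ to a basis. Every symmetric form is then a sum $B_1+B_2+B_3$ with $B_j\eta_j^\sharp=0$: assign the $(k,l)$ and $(l,k)$ entries to some $B_j$ with $j\notin\{k,l\}$.

By Lemma 3, as the $\phi_j$ range over regular quadratic phases, $\nabla^2\psi(q)$ fills a nonempty open set of symmetric forms. By Lemma 3 again, some choice makes $\psi$ regular.

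Now perturb the $\phi_j$ to rational phases. Let $X_j$ and $X_0$ be the perturbed initial-point maps of $\phi_j$ and $\psi$. The legs from $X_j(X_0(y))$ to $X_0(y)$, and from $X_0(y)$ to $y$, form a nearby rational configuration. ∎

For a rational configuration, let $\psi_0$ be the transported phase of $\psi$, and take $\Theta=\psi_0\circ\mu$. Then $\Theta'(s_0)\ne0$, because $d\psi_0$ is null and nonzero and $\mu$ is timelike.

**Proposition 8.** *Take a clean rational configuration and fix a small $r$. For all $\zeta$ supported sufficiently near $s_0$,*
$$I_h(u)=\varepsilon^3h^\nu\Big(\int\zeta(s)A_\nu(s)\,ds+o(1)\Big).\tag{11}$$
*This holds with $\nu=6$ always, and with $\nu=8$ if $\partial_z^3F(x,u(x))$ vanishes near $q$. The functions $A_\nu$ are continuous, and*
$$A_6(s_0)=k_6\,\partial_z^3F(q,u(q)),\qquad A_8(s_0)=k_8\,\big(\partial_z^2F(q,u(q))\big)^2.$$
*The constants $k_6,k_8$ are nonzero and depend only on $g$, the configuration and the probe.*

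*Proof.* Here $K=\{q\}$. Put $\sigma_{jk}=2g(d\psi_j,d\psi_k)$. At $q$, the numbers $\sigma_{12},\sigma_{13},\sigma_{23}$ are nonzero, and their sum is zero because $\eta_0$ is null.

Changing one sign in $\eta_1+\eta_2+\eta_3$ gives a covector whose square is $2\sigma_{jk}\ne0$ for some $j,k$. By Lemmas 5 and 6, all terms are therefore quiet except $-\varepsilon^3GR$ and its complex conjugate, where
$$R=F_3v_1v_2v_3+2F_2(v_1v_{23}+v_2v_{13}+v_3v_{12}).$$

The family $R$ is carried by the single point $(q,\eta_0)$. We may thus replace it by $\rho R$, where $\rho$ is a cutoff equal to one near $q$. Choose $\rho$ before $r$, with support so small that Lemma 4 applies to all four legs and the $\sigma_{jk}$ do not vanish on it.

Near $\operatorname{supp}\rho$ we have $v_j=h^{3/2}e^{i\psi_j/h}c_j$. The operator $\Box_g+F_1$ is elliptic on the graph of $d\psi_j+d\psi_k$. Solving for the amplitude algebraically, order by order, gives
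$$v_{jk}\in h^5e^{i(\psi_j+\psi_k)/h}\Big(\frac{F_2c_jc_k}{2\sigma_{jk}}+h\,\mathcal D_{jk}(F_2c_jc_k)+h^2\mathcal S\Big).\tag{12}$$
Here $\mathcal D_{jk}$ is a first-order differential operator depending only on $g$ and the phases. The formal solution agrees with $v_{jk}$ modulo $O(h^\infty)$, because both have wave front set in the elliptic region.

It follows that $\rho R=h^{9/2}e^{i\psi/h}b$, with
$$b\in\rho\,c_1c_2c_3\,(F_3+h^2\beta F_2^2)+h^3\mathcal S,\qquad\beta=\frac1{\sigma_{12}}+\frac1{\sigma_{13}}+\frac1{\sigma_{23}}.\tag{13}$$
Since the $\sigma_{jk}(q)$ sum to zero,
$$\beta(q)=-\frac{\sigma_{12}^2+\sigma_{13}^2+\sigma_{23}^2}{2\sigma_{12}\sigma_{13}\sigma_{23}}\ne0.$$
If $\partial_z^3F(x,u(x))$ vanishes near $q$, then $F_3\in h^4\mathcal S$ there by (3), and hence $b\in h^2\mathcal S$.

Apply Lemma 4 on the fourth leg to $b$, or to $h^{-2}b$ in the second case. The functions $F_k$ converge uniformly to $\partial_z^kF(x,u(x))$. The $c_j$ converge to functions that are nonzero at $q$. The complex conjugate term contributes $O(h^\infty)$ to $I_h$, since its phase $-2\Theta$ is nonstationary. Now (4) gives (11). ∎

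From here on, assume the hypotheses of Theorem 1. Primes refer to the second model.

**Corollary 9.** *Take a clean configuration in $M$ with $q$ active, and suppose that its data $(p_1,p_2,p_3,y)$ are separated in $M'$. Then all $p_j$ are $g'$-null, and $\Gamma_1',\Gamma_2',\Gamma_3'$ have a common point in $J'^-(y)$.*

*Proof.* Suppose there is no such point. This property and all the hypotheses are open, so by Lemma 7 we may assume the configuration is rational. Lemma 6 in $M'$ gives $I_h(u')=O(\varepsilon^3h^{10})$. Proposition 8 gives $|I_h(u)|\ge c\,\varepsilon^3h^8$, with $c>0$, for a suitable $\zeta$. This contradicts $u\circ\mu=u'\circ\mu$.

Since the three rays meet and are separated, none is a single point. So the $p_j$ are $g'$-null. ∎

## 5. Intersections of two rays

Let $\mathcal B$ be the set of $g$-null directions $p$ over $V$ for which $\Gamma(p)$ or $\Gamma'(p)$ meets $\mu$. It is closed, by (C1).

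It is also nowhere dense. The $g$-null directions form a manifold of dimension $2d-2$. The directions based on $\mu$, and those tangent to a null geodesic of either metric through $\mu$, lie in smooth images of manifolds of dimension at most $d<2d-2$.

**Lemma 10.** *Let $p_1,p_2$ be $g$-null directions over $V$. Suppose that their rays first meet at a point $q\in D$ different from both initial points. Then there is a sequence of configurations satisfying the hypotheses of Corollary 9 whose initial directions tend to $p_1,p_2,p_1$, whose interaction points tend to $q$, and whose observation points tend to $\mu(\tau(q))$.*

*Proof.* We make finitely many arbitrarily small perturbations, each preserving the open conditions already obtained. We describe the rays by $q$, their directions $\theta_j$ at $q$, and their initial points $x_j$. The property that $q$ is the first common point is open in these data.

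*Step 1.* Perturb $p_1$ out of $\mathcal B$, moving $q$ and the other ray with it. Do the same for $p_2$. Now $q\notin\mu$. Put $y=\mu(\tau(q))$, and let $\theta_0$ be the direction at $q$ of a null geodesic to $y$. It differs from $\theta_1$ and $\theta_2$. By (C2), $\Gamma_1\cap\Gamma_2\cap J^-(y)=\{q\}$.

*Step 2.* Move $q$ slightly towards $y$, so that the two points are not conjugate. The curve $\mu$ is transverse to the light cone of $q$. So every nearby point is joined to $\mu$ by a nearby null geodesic that depends continuously on the point.

*Step 3.* The span of $\theta_0,\theta_1,\theta_2$ is a three-dimensional Lorentzian space, whose null directions form a circle. Choose a fourth direction $\theta_3$ on this circle close to $\theta_1$, and a point $x_3$ on its geodesic close to $x_1$. Any three of the four directions are independent. They therefore have nonzero representatives with $\eta_0=\eta_1+\eta_2+\eta_3$, and we have a configuration.

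*Step 4.* Any small change of $q$ and of one incoming direction extends to a small change of the configuration. To see this, use Step 2 for $\theta_0$, choose a second incoming direction nearby, and put the third on the resulting circle. We can thus make $q$ active and put all three $p_j$ outside $\mathcal B$. In particular, $y\notin\Gamma_j\cup\Gamma_j'$.

*Step 5.* Fix $j\ne k$. Move $\theta_j$ on the circle and $x_j$ along its geodesic, keeping $q$, $y$ and the other rays fixed. By (C4), the points $x_j$ obtained by arbitrarily small moves include a two-dimensional surface. This surface is not contained in $\Gamma_k\cup\Gamma_k'$, so we can arrange $x_j\notin\Gamma_k\cup\Gamma_k'$. Do this for each pair $j\ne k$. ∎

**Proposition 11.** *Let $p_1,p_2$ be $g$-null directions over $V\cap D$, and let $q\in\Gamma(p_1)\cap\Gamma(p_2)\cap D$. Then $p_1,p_2$ are $g'$-null, and*
$$\Gamma'(p_1)\cap\Gamma'(p_2)\cap J'^-\big(\mu(\tau(q))\big)\ne\emptyset.$$

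*Proof.* We may take $q$ to be the first common point. By (C1) and compactness, the conclusion passes to limits.

If the rays are tangent at $q$, then one of them starts at $q$; change its direction slightly. If an initial point equals $q$, move it slightly backwards along its geodesic. After these changes $q$ is still the first common point. Now apply Lemma 10 and Corollary 9, and pass to the limit. ∎

The proposition also holds with the two models exchanged. Let $V_0$ be the component of $V\cap D\cap D'$ containing $\mu((-1,1))$. Taking $p_1=p_2$ shows that $g$ and $g'$ have the same null cones on $V_0$. So they are conformal there. Their time orientations agree, because they agree on $\mu$.

Let $\mathcal L$ be the common set of null directions over $V_0$. For $v,w\in\mathcal L$, put
$$\mathcal T(v,w)=\min\{\tau(q):q\in\Gamma(v)\cap\Gamma(w)\cap D\},$$
with value $\infty$ if the set is empty. Proposition 11, applied in both directions, gives
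$$\mathcal T=\mathcal T'\quad\text{on }\mathcal L\times\mathcal L.\tag{14}$$

## 6. The conformal diffeomorphism

For $q\in D$, define its *sky* $\Sigma(q)=\{v\in\mathcal L:q\in\Gamma(v)\}$.

**The sky determines the point.** Suppose that $\Sigma(q)=\Sigma(\hat q)$. Two direct segments from $V_0$ to $q$, with different directions at $q$, give rays whose first common point is $q$. Both rays contain $\hat q$, so $q\le\hat q$. By symmetry and causality, $q=\hat q$.

**Matching the skies.** For $q\in D$ and $q'\in D'$, write $q\rightsquigarrow q'$ if $\tau(q)=\tau'(q')$ and $\Sigma(q)\subset\Sigma'(q')$.

This relation passes to limits. Let $q_k\rightsquigarrow q_k'$ and $q_k\to q\in D$. A subsequence of $q_k'$ converges to some $q'\in\overline{D'}$. Since $V_0$ is open, each $v\in\Sigma(q)$ is a limit of elements of $\Sigma(q_k)$. So $q'\in\Gamma'(v)$ by (C1). Also $q'\le\mu(\tau(q))$ in $M'$. Hence $q'\in D'$ and $q\rightsquigarrow q'$.

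Let $D_0$ be the set of $q\in D$ reached by a direct segment whose initial direction $w$ lies in $\mathcal L\setminus\mathcal B$. It is dense, by (C3) and because $\mathcal B$ is nowhere dense. Fix such $q$ and $w$.

If $v\in\Sigma(q)$ has a different direction at $q$ from $w$, then $\mathcal T(v,w)=\tau(q)$ by (C3). By (14), $\Gamma'(v)$ contains a point $q'\in\Gamma'(w)$ with $\tau'(q')=\tau(q)$. By (C2) there is only one such point on $\Gamma'(w)$, so it does not depend on $v$. These $v$ are dense in $\Sigma(q)$, and therefore $q\rightsquigarrow q'$.

Passing to limits, every $q\in D$ has some $q'$ with $q\rightsquigarrow q'$. The same holds with the models exchanged.

Let $q\in D_0$ and $q\rightsquigarrow q'\rightsquigarrow\hat q$. Then $\hat q\in\Gamma(w)$ and $\tau(\hat q)=\tau(q)$, so $\hat q=q$ by (C2). Thus $\Sigma(q)=\Sigma'(q')$. Passing to limits in both inclusions, we find for every $q\in D$ a point $\Psi(q)\in D'$ with
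$$\Sigma'(\Psi(q))=\Sigma(q),\qquad\tau'(\Psi(q))=\tau(q).$$
This point is unique, and by symmetry $\Psi$ is a bijection. The same limit argument shows that $\Psi$ and $\Psi^{-1}$ are continuous.

**$\Psi$ is the identity on $V_0$.** If $v\in\mathcal L$ is based at $q$, then $\tau(q)=\mathcal T(v,v)=\tau'(q)$. The points $q$ and $\Psi(q)$ both lie on $\Gamma'(v)$ and have the same value of $\tau'$. If $v\notin\mathcal B$, they coincide by (C2). Density and continuity give $\Psi=\mathrm{id}$ on $V_0$.

**Smoothness and conformality.** Let $q'=\Psi(q)$. The null directions $\theta'$ at $q'$ whose geodesics meet $V_0$ strictly before $q'$ form a nonempty open set.

Fix such a direction, and take $v\in\Sigma'(q')=\Sigma(q)$ on its geodesic. By (C4), we can slide the base point $x$ of $v$ so that it is distinct from, and not conjugate to, both $q$ in $M$ and $q'$ in $M'$. Let $\lambda$ be a short timelike curve in $V_0$ with $\lambda(0)=x$.

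Invert the exponential map near the segment from $x$ to $q$, and consider the equation
$$g\big(\exp_{\lambda(s)}^{-1}z,\exp_{\lambda(s)}^{-1}z\big)=0.$$
By the first variation formula, its derivative in $s$ at $(0,q)$ is nonzero. It therefore defines a smooth function $s=e(z)$ near $q$, and $de(q)$ is a nonzero null covector. The same construction in $M'$ gives $e'$, with $de'(q')$ spanning $\theta'$.

For $z$ near $q$, the geodesic from $\lambda(e(z))$ to $z$ has an initial direction $v(z)$ near $v$. The point $\Psi(z)$ lies on $\Gamma'(v(z))$ and is near $q'$. By (C1) and local uniqueness,
$$e'\circ\Psi=e\quad\text{near }q.$$

Choose $d$ independent directions $\theta'$. The corresponding functions $e'$ are coordinates near $q'$, so $\Psi$ is smooth. By symmetry, so is $\Psi^{-1}$.

The identity $\Psi^*de'=de$ also shows that $d\Psi^*$ maps an open piece of the $g'$-null cone into the $g$-null cone. For $d\ge3$, such a piece determines a Lorentzian form up to a positive factor. Hence $\Psi^*g'=e^{2\omega}g$. The time orientation is preserved on $V_0$, and so on the connected set $D$.

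## 7. The coefficients

Identify $D'$ with $D$ by $\Psi$. We use the conformal identity
$$e^{(\alpha+2)\omega}\Box_{g'}(e^{-\alpha\omega}w)=\Box_gw-w\,e^{-\alpha\omega}\Box_ge^{\alpha\omega}.$$

Take probes supported in $V_0$, and multiply the expansion (4) of $u'$ by $e^{\alpha\omega}$. Since $D$ is causally convex, the result is an expansion of $\tilde u$ on $D$ of the form (4)–(5), with metric $g$, nonlinearity $\tilde F$, and amplitudes $e^{(\alpha+2)\omega}\chi_j$. The calculations of Sections 3 and 4 apply to it with the same legs and phases as for $u$.

**The factor on $V_0$.** Take a leg from $x\in V_0$ to $y\in\mu((-1,1))$ with a regular rational phase. Apply $I_h$, with $\Theta=\psi\circ\mu$, to (9) for $u$ and for $u'=e^{-\alpha\omega}\tilde u$. Equality of the traces gives
$$(\alpha+2)\,\omega(x)=\alpha\,\omega(y).$$
By approximation, this holds for every leg from $V_0$ to $\mu((-1,1))$. Letting $x\to y$ gives $\omega=0$ on $\mu$. Every $x\in V_0\setminus\mu$ has a leg to $\mu(\tau(x))$, so $\omega=0$ on $V_0$. This completes the proof of (a).

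From now on, $u$ and $\tilde u$ have the same probe amplitudes and the same trace on $\mu$.

**A differentiation rule.** The leading amplitude $c_\infty$ in (9) is now the same for $u$ and $\tilde u$. By (10), for smooth $H,\tilde H$,
$$H(x,u)=\tilde H(x,\tilde u)\text{ on }D\quad\Longrightarrow\quad\partial_zH(x,u)=\partial_z\tilde H(x,\tilde u)\text{ on }D.$$
To prove (b), it therefore suffices to show that the continuous function
$$E=\partial_z\tilde F(x,\tilde u)-\partial_zF(x,u)$$
vanishes on $D$.

**Leading terms.** By (C3) and Lemmas 10 and 7, the interaction points of clean rational configurations with $x_j\in V_0$ are dense in $D$. Proposition 8 with $\nu=6$ gives
$$\partial_z^3F(x,u)=\partial_z^3\tilde F(x,\tilde u)\quad\text{on }D.$$
On the interior of the zero set of this function, the case $\nu=8$ gives $(\partial_z^2F(x,u))^2=(\partial_z^2\tilde F(x,\tilde u))^2$.

By (3), $\tilde F_3-F_3\in h^4\mathcal S$. Near a point of type (A2) we also have $F_3\in h^4\mathcal S$, and $\tilde F_2\in\pm F_2+h^4\mathcal S$ with a fixed sign.

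**The next order.** Take a clean rational configuration with $x_j\in V_0$ and $q$ active. Denote its four legs by $\gamma_j$, with parameters running from $0$ to $T_j$. Put $\nu=6$ in case (A1) and $\nu=8$ in case (A2).

Subtract the calculations of Proposition 8 for $\tilde u$ and for $u$. The leading terms cancel. By the preceding paragraph, the differences of the nonlinear coefficients do not contribute at relative order $h$; the sign cancels because $F_2$ occurs twice. The terms $h\mathcal D_{jk}$ in (12) do not contribute either, since $\tilde c_j-c_j\in h\mathcal S$.

At relative order $h$, only the corrections (7) on the four legs remain. Since $\tilde F_1-F_1\to E$ locally uniformly and $\nu+1<10$, we obtain
$$0=I_h(\tilde u)-I_h(u)=\frac i2\,\varepsilon^3h^{\nu+1}\Big(\int\zeta A_\nu J\,ds+o(1)\Big),$$
where $J$ is continuous and $J(s_0)$ is the sum of the integrals of $E$ over the four legs. As $A_\nu(s_0)\ne0$ and $\zeta$ is arbitrary,
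$$\sum_{j=0}^3\int_0^{T_j}E(\gamma_j(t))\,dt=0.\tag{15}$$

**Removing the incoming legs.** Let $q_0\in D\setminus\mu$, and let $\gamma$ be a null geodesic from $q_0$ to $y=\mu(\tau(q_0))$. Let $q$ be an interior point of $\gamma$. Then $\tau(q)=\tau(q_0)$. By the corner argument, $\gamma$ is the only null geodesic from $q$ to $y$.

Choose a direct segment from $V_0$ to $q$ that is not tangent to $\gamma$, and a sequence of other direct segments to $q$, with different directions, converging to it. Lemmas 10 and 7 give configurations satisfying (15) whose three incoming segments all converge to the chosen one. Their outgoing segments converge to the part of $\gamma$ from $q$ to $y$.

Identity (15) is unchanged when all four covectors are multiplied by a common factor. So we may normalise $\eta_0$ in an auxiliary Riemannian metric, and write $\eta_j=\ell_j\theta_j$ with $\theta_j$ a unit covector.

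Squaring $\eta_0-\eta_2=\eta_1+\eta_3$ and $\eta_0-\eta_3=\eta_1+\eta_2$, and multiplying the results, gives
$$\ell_1^2=\frac{g(\eta_0,\theta_2)\,g(\eta_0,\theta_3)}{g(\theta_1,\theta_2)\,g(\theta_1,\theta_3)}\longrightarrow\infty.$$
Likewise $|\ell_2|,|\ell_3|\to\infty$. Hence $T_1,T_2,T_3\to0$, and (15) shows that the integral of $E$ along $\gamma$ from $q$ to $y$ is zero.

Differentiating in $q$ along $\gamma$ gives $E=0$ on $\gamma$, and so $E(q_0)=0$. By continuity, $E=0$ on $D$. This completes the proof of Theorem 1. ∎

## 8. Proof of Theorem 2

Embed $Z$ in Minkowski space by $(s,x')\mapsto(s,x'/2)$. Take $F=az^2$, with $a$ a nonzero constant so small that the solution $u$ exists. It is smooth by (2).

Choose a ball $O$ with closure in $D\setminus Z$ such that $u$ is either nowhere zero or identically zero on $\overline O$. Let $g'$ be a smooth, $C^2$-small perturbation of $g$, compactly supported in $O$, that is not locally conformally flat. Such perturbations exist for $d\ge3$: make the Weyl tensor, or the Cotton tensor if $d=3$, nonzero at a point. The metric $g'$ is globally hyperbolic, and $O\subset D'$.

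If $u=0$ on $O$, put $a'=a$. Otherwise put
$$a'=-\frac{\Box_{g'}u}{u^2}\ \text{ on }O,\qquad a'=a\ \text{ elsewhere}.$$
Since $f=0$ on $O$, the function $a'$ equals $a$ near $\partial O$ and is uniformly close to $a$. So it is smooth and nowhere zero.

In both cases $\Box_{g'}u+a'u^2=f$. Since $u$ vanishes at early times, it is also the solution in the second model. But $D$ is conformally flat and $D'$ is not. ∎
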